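\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}[lemma]{Definition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[lemma]{\bf Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HD}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}

\title[Distance-standard singular integrals]{Singular integrals with distance-standard kernels and geometric regularity}
\author{Claude}
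\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 28A75, 42B20. Secondary: 35R11}
\keywords{Uniform rectifiability, David--Semmes problem, reflectionless measures, regularized distance}

\begin{document}

\begin{abstract}
Multiply the $d$-dimensional Riesz kernel by any function which is bounded above and below by positive constants and obeys scale-invariant derivative bounds. We prove that if the resulting singular integral is bounded on $L^2$ of a $d$-Ahlfors regular measure, then $d$ is an integer and the measure is uniformly rectifiable. Every even multiplier thus gives a characterization of uniform rectifiability by a single operator, in every dimension and co-dimension. The multiplier need not be homogeneous, radial, or close to a constant at any scale, and it may change from one ball to the next.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

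Can the regularity of a set be read off from a single singular integral? David and Semmes \cite{DS1} proved that an Ahlfors regular measure of integer dimension $d$ in $\R^n$ is uniformly rectifiable exactly when \emph{all} smooth odd Calder\'on--Zygmund kernels give bounded operators on $L^2$, and they asked whether the Riesz kernel $z/|z|^{d+1}$ alone suffices. This was proved for $d=1$ by Mattila, Melnikov and Verdera \cite{MMV} and for $d=n-1$ by Nazarov, Tolsa and Volberg \cite{NTV}. A proof for $2\le d\le n-2$ is given in a recent preprint of OpenAI \cite{O}. For non-integer $d$, Vihtil\"a \cite{V} showed that the Riesz transform is never bounded.

These theorems leave open how much of the Riesz kernel is really needed. The argument of \cite{MMV} rests on an algebraic identity and that of \cite{NTV} on harmonicity, and both are lost when the kernel is modified. The known substitutes include special planar kernels for which the algebra survives \cite{CMPT}, and gradients of single layer potentials with H\"older coefficients \cite{PPT}, which at small scales approach a Riesz kernel in suitable coordinates. Radial multiples of the Riesz kernel are known to characterize uniform rectifiability when the whole family is used at once \cite{JNT}.

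The picture is different for the regularized distances of \cite{DFM,DEM}. Engelstein, Jeznach and Mayboroda \cite{EJM} studied
\[
D_{K,\mu,\alpha}(x)=\Big(\int \frac{K(x-y)}{|x-y|^{d+\alpha}}\,d\mu(y)\Big)^{-1/\alpha},\qquad \alpha>0,
\]
and found that a Carleson estimate on the oscillation of $|\nabla D_{K,\mu,\alpha}|$ forces uniform rectifiability for essentially every positive $K$. They observed that the Riesz transform appears formally in $\nabla D_{1,\mu,\alpha}$ at $\alpha=-1$. They also stressed that no comparable freedom was known for singular integrals, and that none of the substitutes for the Riesz kernel applied to lower dimensional sets.

The purpose of this paper is to show that singular integrals have the same freedom. To state the results we need some definitions.

Throughout, $0<d<n$, and $d$ is not assumed to be an integer. The measure $\mu$ is $d$-Ahlfors regular in $\R^n$, with support $E$:
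\begin{equation}\label{e:AR}
C_0^{-1}r^d\le\mu(B(x,r))\le C_0r^d,\qquad x\in E,\ r>0.
\end{equation}
For integer $d$, we call $\mu$ \emph{rectifiable} if it is carried by countably many Lipschitz images of $\R^d$. We call it \emph{uniformly rectifiable} if there are $\theta,M>0$ such that in each ball $B(x,r)$ as above, $\mu$ gives mass at least $\theta r^d$ to an $M$-Lipschitz image of a $d$-dimensional ball of radius $r$. The following class is taken from \cite{EJM}.

\begin{defn}
A function $K\in C^2(\R^n\setminus\{0\})$ is a distance-standard kernel if $\inf K>0$ and $|z|^m|\nabla^mK(z)|$ is bounded for $m=0,1,2$.
\end{defn}

To such a $K$ we attach the operators
\[
T_{K,\eps}f(x)=\int_{|x-y|>\eps}K(x-y)\frac{x-y}{|x-y|^{d+1}}\,f(y)\,d\mu(y),
\]
and we say that $T_K$ is bounded on $L^2(\mu)$ if they are bounded uniformly in $\eps>0$. We also set $T_K^{\max}(x)=\sup_{\eps>0}|T_{K,\eps}1_{B(x,1)}(x)|$. We ask for which $K$ the following statements are true:
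\begin{align}
&\mu\text{ is uniformly rectifiable}\iff T_K\text{ is bounded on }L^2(\mu),\label{q1}\\
&\mu\text{ is rectifiable}\iff T_K^{\max}<\infty\ \ \mu\text{-a.e.}\label{q2}
\end{align}
The answer is that evenness, which makes the kernel of $T_K$ odd, is all that is required.

\begin{thm}[Main Theorem]\label{t:main}
Let $\mu$ be $d$-Ahlfors regular in $\R^n$, $0<d<n$, and let $K$ be any distance-standard kernel. If $T_K$ is bounded on $L^2(\mu)$, then $d$ is an integer and $\mu$ is uniformly rectifiable. In particular, \eqref{q1} holds for every even distance-standard kernel.
\end{thm}

\begin{thm}\label{t:max}
Let $\mu$ be as above and let $K$ be an even distance-standard kernel. Then $T_K^{\max}<\infty$ $\mu$-almost everywhere if and only if $d$ is an integer and $\mu$ is rectifiable.
\end{thm}

To our knowledge Theorem \ref{t:main} is new for general $K$ even when $d=1$ and $n=2$. It may be compared with \cite{EJM}, where a radial $K$ can characterize uniform rectifiability through $D_{K,\mu,\alpha}$ only if it tends to constants at zero and at infinity. Here $K$ may oscillate by a large factor at every scale and in every direction.

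Both theorems come from a local criterion in which the kernel is not fixed in advance. Fix $\Lambda\ge1$, and let $\cK$ be the class of even, locally Lipschitz functions on $\R^n\setminus\{0\}$ with
\[
\Lambda^{-1}\le K\le\Lambda,\qquad |\nabla K(z)|\le\Lambda/|z|.
\]
A \emph{test function} for $\mu$ is a compactly supported Lipschitz function $\phi$ with $\int\phi\,d\mu=0$. The pairing $\langle T_K1,\phi\rangle$ makes sense for $K\in\cK$ without any boundedness assumption (see Section \ref{ss:pairing}).

\begin{defn}\label{d:bal}
Let $x\in E$ and $r,\delta>0$. The pair $(x,r)$ is $\delta$-balanced if there is some $K\in\cK$ such that $|\langle T_K1,\phi\rangle|\le\delta r^d$ for all test functions $\phi$ with $\spt\phi\subset B(x,r/\delta)$ and $\Lip\phi\le1/r$.
\end{defn}

We use the dyadic cubes of David and Christ \cite{Da,Ch}. These form nested partitions of $E$, one for each side length $\ell(Q)\in2^{\Z}$, and each cube has a center $x_Q\in Q$ with
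\[
E\cap B(x_Q,c_1\ell(Q))\subset Q\subset B(x_Q,C_1\ell(Q)),\qquad c_1\le1\le C_1.
\]
A cube is said to have a property when the pair $(x_Q,\ell(Q))$ has it. A family $\mathcal B$ of cubes is \emph{Carleson} if $\sum_{Q\in\mathcal B,\,Q\subset R}\mu(Q)\le C\mu(R)$ for all cubes $R$.

\begin{thm}\label{t:local}
Let $\mu$ be $d$-Ahlfors regular in $\R^n$, $0<d<n$.
\begin{enumerate}[(a)]
\item The cubes which are not $\delta$-balanced form a Carleson family for every $\delta>0$ if and only if $d$ is an integer and $\mu$ is uniformly rectifiable.
\item Suppose that for every $\delta>0$ and $\mu$-almost every $x$, the pair $(x,r)$ is $\delta$-balanced for all small $r$. Then $d$ is an integer and $\mu$ is rectifiable.
\end{enumerate}
\end{thm}

Since $K$ may depend on the ball, we can also treat operators which are not convolutions. The condition below is modeled on the weak Carleson condition on elliptic coefficients in \cite{DM}.

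\begin{cor}\label{c:var}
Let $a(x,y)$ be symmetric, with $\Lambda^{-1}\le a\le\Lambda$ and $|\nabla_xa(x,y)|\le\Lambda/|x-y|$. Suppose that for each $\eps>0$, all cubes $Q$ outside a Carleson family admit some $K\in\cK$ with
\[
|a(x,y)-K(x-y)|\le\eps\quad\text{for }x,y\in E\cap B(x_Q,\ell(Q)/\eps),\ |x-y|\ge\eps\ell(Q).
\]
If the truncations of the kernel $a(x,y)(x-y)|x-y|^{-d-1}$ are uniformly bounded on $L^2(\mu)$, then $d$ is an integer and $\mu$ is uniformly rectifiable.
\end{cor}

We do not know whether the Carleson condition on $a$ can be dropped, and we prove nothing without Ahlfors regularity. The lower bound on $K$ cannot simply be replaced by $K\ge0$, $K\not\equiv0$ (Remark \ref{r:pos}).

Let us say where the difficulty lies. Limits of balanced balls are reflectionless measures in the sense of Jaye and Nazarov \cite{JN}, and one would like to show that these are multiples of Hausdorff measure on a plane. For general $K$ this is false: a plane can carry a reflectionless measure with oscillating density (Section \ref{ss:example}). Near such a measure the heights solve an equation with variable coefficients, and we have no improvement of flatness. We therefore allow flatness to deteriorate at the scales where the density oscillates. A weak type estimate for a projection of $\mu$ shows that this happens only boundedly often on a large set, and the same projection keeps the approximating planes from turning.

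Several ingredients are borrowed. The reduction of dimension at touching points comes from \cite{V} and from the flat cells of \cite{NTV}, and the Bessel inequality for Lipschitz test functions is from \cite{NTV}. The decay of excess follows the scheme of De Giorgi and Allard \cite{All}, used for non-local problems in \cite{CRS}. Tolsa \cite{T1} recognized that the normal part of the Riesz transform controls the height of a flat Lipschitz graph. The control of slopes by the maximal function of a projection goes back to \cite{DS3}. We do not use \cite{O} and have not compared the two arguments. For $K\equiv1$ they may well overlap, and in that case we claim neither the statement nor the method.

The paper is organized as follows. In Section \ref{s:refl} we show that balanced balls contain very flat balls, and that flat balanced balls have no holes. In Section \ref{s:reg} we prove the decay of excess at scales where the density is almost constant. Section \ref{s:rect} contains the main construction, Proposition \ref{p:persist}, and the geometric conclusions of Theorem \ref{t:local}. In Appendix \ref{app} we check that bounds on operators imply balance, and deduce the remaining statements.

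\section{Reflectionless measures}\label{s:refl}

Unless we say otherwise, constants $C,c$ depend only on $n,d,C_0,\Lambda$. Such constants are called structural. We write $B_R=B(0,R)$, and fix a smooth $\chi$, radial, with $1_{B_1}\le\chi\le1_{B_2}$.

Let $\cA$ be the set of measures which satisfy \eqref{e:AR} and have $0$ in their support. It is compact and metrizable for weak convergence, and along convergent sequences the supports converge locally in Hausdorff distance. The class $\cK$ is compact for locally uniform convergence away from $0$. Both classes are invariant under rotations. For $x\in E$ we put $\mu_{x,r}(A)=r^{-d}\mu(x+rA)$, so that $\mu_{x,r}\in\cA$. Also $K(r\,\cdot)\in\cK$ when $K\in\cK$.

\subsection{The pairing and its limits}\label{ss:pairing}
Let $K\in\cK$ and $k(z)=K(z)|z|^{-d-1}$. For locally Lipschitz $u,\phi$ and a bounded set $U$, define
\[
\cE^U(u,\phi)=\frac12\iint_{U\times U}k(x-y)(u(x)-u(y))(\phi(x)-\phi(y))\,d\mu(x)\,d\mu(y).
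\]
Vector-valued $u$ are treated componentwise. Suppose that $\phi$ is a test function supported in $B(x_0,r)$ and that $B(x_0,2r)\subset U\subset U'$. As $\phi$ has mean zero, $\cE^{U'}(u,\phi)-\cE^U(u,\phi)$ equals
\[
\int_{U'\setminus U}\int\phi(x)\big[k(x-y)u(x)-(k(x-y)-k(x_0-y))u(y)\big]\,d\mu(x)\,d\mu(y).
\]
Hence, if $\int|u(y)|(1+|y|)^{-d-2}d\mu<\infty$, the limit $\cE(u,\phi)=\lim_{U\uparrow\R^n}\cE^U(u,\phi)$ exists, and
\begin{equation}\label{e:tail}
|\cE(u,\phi)-\cE^U(u,\phi)|\le C\int_{U^c}\Big(\frac{\|u\phi\|_{L^1(\mu)}}{|y-x_0|^{d+1}}+\frac{r\|\phi\|_{L^1(\mu)}|u(y)|}{|y-x_0|^{d+2}}\Big)d\mu(y).
\end{equation}
Adding a constant to $u$ does not change $\cE(u,\phi)$. We \emph{define} $\langle T_K1,\phi\rangle=\cE(\id,\phi)$, where $\id(y)=y$. Applying \eqref{e:tail} to $u(y)=y-x_0$ gives
\begin{equation}\label{e:tail2}
|\cE(\id,\phi)-\cE^U(\id,\phi)|\le C\frac rR\|\phi\|_{L^1(\mu)}\quad\text{if }U\supset B(x_0,R),\ R\ge2r.
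\end{equation}
A change of variables shows that $(x,r)$ is $\delta$-balanced for $\mu$ exactly when $(0,1)$ is $\delta$-balanced for $\mu_{x,r}$.

We measure the size and the energy of a function by
\[
\|u\|_R^2=R^{-d}\int_{B_R}|u|^2d\mu,\qquad I_R(u)=\iint_{B_R\times B_R}\frac{|u(x)-u(y)|^2}{|x-y|^{d+1}}\,d\mu(x)\,d\mu(y).
\]
For $0<s<1/2$ let $k^s=(1-\chi(\cdot/s))k$ and
\[
L^s\phi(y)=\int k^s(y-x)(\phi(y)-\phi(x))\,d\mu(x).
\]
If $\phi$ is a test function then $L^s\phi(y)=O(|y|^{-d-2})$ at infinity, and the part of $\cE(u,\phi)$ coming from $k^s$ is $\int uL^s\phi\,d\mu$. We estimate the other part by Cauchy--Schwarz and the bound $\int_{B(x,2s)}|x-y|^{1-d}d\mu(y)\le Cs$. For $\spt\phi\subset B_R$ and $R\ge1$ this gives
\begin{equation}\label{e:diag}
\Big|\cE(u,\phi)-\int uL^s\phi\,d\mu\Big|\le CR^{d/2}\Lip(\phi)\,I_{2R}(u)^{1/2}s^{1/2}.
\end{equation}

In the next lemma, objects with index $j$ are computed with $\mu_j$ and $K_j$.

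\begin{lemma}\label{l:limit}
Let $\mu_j\to\nu$ in $\cA$ and $K_j\to K$ in $\cK$. Let $u_j$ be locally Lipschitz, with $\|u_j\|_R\le AR^{3/2}$ and $\sup_jI_R(u_j)<\infty$ for all $R\ge1$, and let $u_j\mu_j\to u\nu$ weakly. Suppose that $\cE_j(u_j,\phi_j)\to0$ whenever the $\phi_j$ are test functions for $\mu_j$ with uniformly bounded supports and Lipschitz constants. Then $\|u\|_R\le AR^{3/2}$ for $R\ge1$, and
\begin{equation}\label{e:weak}
\lim_{s\to0}\int uL^s\phi\,d\nu=0
\end{equation}
for every test function $\phi$ for $\nu$.
\end{lemma}

\begin{proof}
The bound on $u$ follows by duality with continuous functions. Put $\phi_j=\phi-c_j\chi$, where $c_j=\int\phi\,d\mu_j/\int\chi\,d\mu_j\to0$. For fixed $s$, the functions $L^s_j\phi_j$ are equicontinuous, converge pointwise to $L^s\phi$, and are bounded by $C(s,\phi)(1+|y|)^{-d-2}$. Moreover $\int_{|y|>R}|u_j||y|^{-d-2}d\mu_j\le CAR^{-1/2}$. Therefore $\int u_jL_j^s\phi_j\,d\mu_j\to\int uL^s\phi\,d\nu$. By \eqref{e:diag}, this limit is $O(s^{1/2})$.
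\end{proof}

Call $\nu\in\cA$ \emph{reflectionless} if, for some $K\in\cK$, we have $\cE(\id,\phi)=0$ for all test functions $\phi$. Let $\cR$ be the set of these measures. Taking $u_j=\id$ in Lemma \ref{l:limit} and using \eqref{e:diag} for the limit measure, we obtain the following.

\begin{cor}\label{c:limit}
If $\mu_j\to\nu$ in $\cA$, and $(0,1)$ is $\delta_j$-balanced for $\mu_j$ with $\delta_j\to0$, then $\nu\in\cR$. In particular $\cR$ is closed.
\end{cor}

Note also that $\nu_{y,t}\in\cR$ whenever $\nu\in\cR$, $y\in\spt\nu$ and $t>0$.

\subsection{Flat balls and the absence of holes}

\begin{lemma}\label{l:half}
Let $\nu\in\cR$ be supported in $\{\ell\ge0\}$, where $\ell(y)=y\cdot\xi$ and $|\xi|=1$. Then every limit of $\nu_{0,t}$ as $t\to0$ is supported in $\{\ell=0\}$.
\end{lemma}

\begin{proof}
Let $\chi_t=\chi(\cdot/t)/\int\chi(\cdot/t)\,d\nu$. For $t<1$, $\chi_t-\chi_1$ is a test function supported in $B_3$, so \eqref{e:tail2} gives $|\cE^{B_6}(\ell,\chi_t-\chi_1)|\le C$. Since $\Lip\chi_t\le Ct^{-d-1}$, we also have $|\cE^{B_6}(\ell,\chi_1)|\le C$ and $|\cE^{B_{6t}}(\ell,\chi_t)|\le C$. It follows that
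\[
\Big|\int_{B_6\setminus B_{6t}}\int\chi_t(x)k(x-y)\ell(x-y)\,d\nu(x)\,d\nu(y)\Big|\le C.
\]
In this integral $|k(x-y)\ell(x-y)+k(y)\ell(y)|\le Ct|y|^{-d-1}$, and the right side has bounded integral over $B_{6t}^c$. Thus $\int_{B_6\setminus B_{6t}}k\ell\,d\nu\le C$. The integrand is non-negative and $K\ge\Lambda^{-1}$, so $\ell(y)|y|^{-d-1}$ is integrable on $B_6$. Consequently, for each $R$,
\[
\int_{B_R}\ell\,d\nu_{0,t}\le R^{d+1}\int_{B_{Rt}}\frac{\ell(y)}{|y|^{d+1}}\,d\nu(y)\to0.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:tangent}
Let $\nu\in\cR$. Then $d$ is an integer, and there are $y_j\in\spt\nu$ and $t_j>0$ with $|y_j|+t_j\to0$ such that $\nu_{y_j,t_j}$ converges to a measure whose support is a $d$-plane. If $\nu$ is carried by a $d$-plane, then its support is the whole plane.
\end{lemma}

\begin{proof}
Suppose that $\omega\in\cR$ is supported in a subspace $W$ but $\spt\omega\ne W$. Take $z\in W\setminus\spt\omega$ and a closest point $y\in\spt\omega$ to $z$. Any limit of $\omega_{y,t}$ as $t\to0$ is supported in $\{x\in W:x\cdot(y-z)\ge0\}$. By Lemma \ref{l:half}, one more blow-up yields a measure of $\cR$ supported in a proper subspace of $W$. The support of a measure of $\cA$ has Hausdorff dimension $d$, so this is impossible when $\dim W=d$. This proves the last assertion.

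The limits of sequences $\nu_{y_j,t_j}$ with $|y_j|+t_j\to0$ form a non-empty closed subset of $\cR$, stable under $\omega\mapsto\omega_{y,t}$. Choose in it an $\omega$ whose support spans a subspace $W$ of least dimension. By the first paragraph $\spt\omega=W$, and so $d=\dim W$.
\end{proof}

By Corollary \ref{c:limit} and compactness we conclude:
\begin{equation}\label{e:nonint}
\text{if $d$ is not an integer, then for some $\delta>0$ no pair is $\delta$-balanced.}
\end{equation}
The hypotheses on balance in Theorem \ref{t:local} therefore force $d$ to be an integer. We assume that it is one from here to the end of Section \ref{s:rect}.

We need two notions of flatness. For $x\in E$, the pair $(x,r)$ is \emph{$\tau$-flat} if there is a $d$-plane $P\ni x$ such that every point of $E\cap B(x,r/\tau)$ is within $\tau r$ of $P$, and every point of $P\cap B(x,r/\tau)$ is within $\tau r$ of $E$. The \emph{excess} is $e(x,r)=\inf_Pe(x,r;P)$, the infimum being over all $d$-planes, where
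\[
e(x,r;P)=\sup_{R\ge r}\Big(\frac rR\Big)^{1/2}\Big(\frac1{R^{d+2}}\int_{B(x,R)}\dist(y,P)^2\,d\mu(y)\Big)^{1/2}.
\]
We write $e_\mu$ when the measure has to be specified. Thus $e_\mu(x,r)=e_{\mu_{x,r}}(0,1)$.

In $e_\mu(0,1)$ only planes meeting a fixed ball matter. For those planes the terms with large $R$ are $O(R^{-1/2})$, and the supremum is the same for open and for closed balls. It follows that the infimum is attained and that $\mu\mapsto e_\mu(0,1)$ is continuous on $\cA$. It vanishes exactly when $\mu$ is carried by a $d$-plane.

\begin{lemma}\label{l:flat}
\begin{enumerate}[(a)]
\item For every $\eps>0$ there are $\delta,c>0$ with the following property. If $(x,r)$ is $\delta$-balanced, there are $y\in E$ and $t\ge cr$ with $B(y,10t)\subset B(x,c_1r)$ and $e(y,t)\le\eps$.
\item For every $\tau>0$ there is $\eps>0$ such that every $\eps$-balanced pair with $e(x,r)\le\eps$ is $\tau$-flat.
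\end{enumerate}
\end{lemma}

\begin{proof}
If either statement fails, rescale a sequence of counterexamples to $(x,r)=(0,1)$ and pass to a limit $\nu\in\cR$. For (a), Lemma \ref{l:tangent} gives $(y,t)$ with $|y|+10t<c_1$ and $e_\nu(y,t)<\eps$. By continuity, nearby points work for the approximating measures. For (b), $e_\nu(0,1)=0$, so by Lemma \ref{l:tangent} the support of $\nu$ is a whole $d$-plane, and the supports converge to it. Both conclusions are contradictions.
\end{proof}

\begin{rmk}\label{r:near}
The following is immediate from the definitions. Given $\delta>0$ and $H\ge1$ there is $\delta'>0$ such that, if $(x,r)$ is $\delta'$-balanced, then $(y,t)$ is $\delta$-balanced whenever $y\in E$, $|y-x|\le Hr$ and $r/H\le t\le Hr$. The same holds with ``flat'' in place of ``balanced''.
\end{rmk}

\subsection{Reflectionless measures with oscillating density}\label{ss:example}
Lemma \ref{l:tangent} says nothing about the density on the plane, and there is a reason. Let $\nu=(1+\frac12\cos x_1)\HD^d|_{\R^d}$ and let $K$ be radial, equal to $1$ outside an annulus. Since $k(v)v$ is odd,
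\[
\mathrm{p.v.}\int k(x-y)(x-y)\,d\nu(y)=\tfrac12\lambda(K)(\sin x_1,0,\dots,0),\qquad x\in\R^d,
\]
where
\[
\lambda(K)=\int_0^\infty K(t)g(t)\frac{dt}t,\qquad g(t)=\int_{\mathbb S^{d-1}}\omega_1\sin(t\omega_1)\,d\omega.
\]
Here $\lambda(1)$ is a positive multiple of $\int_0^\infty t^{-1}\sin t\,dt$, while $g$, a multiple of $t^{1-d/2}J_{d/2}(t)$, takes negative values. Add to $1$ a suitable non-negative bump supported where $g<0$. The result is a radial distance-standard kernel with $\lambda(K)=0$, for which $\nu$ is reflectionless. So the equation does not force the density to be constant, and the hypothesis on $\gamma$ in the next section is not automatic.

\section{A regularity theory for the heights}\label{s:reg}

If $\nu$ is reflectionless, every affine function $u$ solves the linear equation $\cE(u,\phi)=0$. This applies in particular to the height above any plane, and we now exploit it.

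\subsection{An energy estimate and a Liouville theorem}

\begin{lemma}\label{l:cacc}
Let $\nu\in\cA$, $K\in\cK$ and $R>0$. Let $u$ be smooth, with $\|u\|_S\le A(S/R)^{3/2}$ for $S\ge R$, and suppose that $\cE(u,\phi)=0$ for all smooth test functions. Then $I_R(u)\le CA^2R^{d-1}$.
\end{lemma}

\begin{proof}
We may assume that $R=1$ and that $u$ is scalar. Let
\[
w=u-\frac{\int u\chi^2d\nu}{\int\chi^2d\nu}.
\]
Then $\|w\|_S\le CAS^{3/2}$ for $S\ge1$, and $\phi=w\chi^2$ is a test function. By \eqref{e:tail}, $|\cE^{B_6}(w,\phi)|\le CA^2$. Now use the identity
\begin{multline*}
(w(x)-w(y))(\phi(x)-\phi(y))\\=\big((w\chi)(x)-(w\chi)(y)\big)^2-w(x)w(y)(\chi(x)-\chi(y))^2.
\end{multline*}
The last term contributes at most $C\iint_{B_6\times B_6}w(x)^2|x-y|^{1-d}\,d\nu\,d\nu\le CA^2$ in absolute value. Hence $I_1(u)\le I_6(w\chi)\le CA^2$.
\end{proof}

\begin{lemma}\label{l:liouville}
Let $\nu\in\cA$ be a constant multiple of $\HD^d|_{\R^d}$, and let $K\in\cK$. Suppose that $u\in L^2_{loc}(\nu)$ satisfies $\|u\|_R\le AR^{3/2}$ for $R\ge1$, and \eqref{e:weak} for all smooth test functions. Then $u$ is affine.
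\end{lemma}

\begin{proof}
The operators $L^s$ commute with translations of $\R^d$, so mollifications of $u$ satisfy the same hypotheses. We may thus assume that $u$ is smooth. Then $\cE(u,\phi)=0$ for smooth test functions, by \eqref{e:diag}.

Let $w$ be any smooth solution of this equation with $\|w\|_R=O(R^\beta)$ as $R\to\infty$, where $\beta\le3/2$. For $h\in\R^d$ with $|h|\le1$, the difference $\Delta_hw=w(\cdot+h)-w$ is again a solution. Compare both $w(x+h)$ and $w(x)$ with $w(y)$, and average over $y\in B(x,1)$. With Lemma \ref{l:cacc} this gives
\[
\int_{B_R}|\Delta_hw|^2d\nu\le CI_{R+2}(w)=O(R^{2\beta+d-1}).
\]
In other words, $\|\Delta_hw\|_R=O(R^{\beta-1/2})$. Starting from $u$ and iterating $m=d+4$ times, we find $\int_{B_R}|\Delta_{h_1}\cdots\Delta_{h_m}u|^2d\nu=O(R^{-1})$. So all these differences vanish, and $u$ is a polynomial. By its growth it is affine.
\end{proof}

\subsection{Decay of the excess}
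Let $\mathcal F\subset\cA$ be the closed set of constant multiples of $\HD^d$ on $d$-planes. Fix a metric on $\cA$ inducing weak convergence, and let $\gamma(x,r)$ be the distance from $\mu_{x,r}$ to $\mathcal F$.

\begin{lemma}\label{l:decay}
There are structural constants $\rho\in(0,1/2)$ and $\eta>0$ such that if $\nu\in\cR$ and $\gamma(0,1)\le\eta$, then $e(y,\rho)\le\frac13e(0,1)$ for all $y\in\spt\nu$ with $|y|\le1$.
\end{lemma}

\begin{proof}
We choose $\rho$ at the end. If no $\eta$ works, there are counterexamples $\nu_j,K_j,y_j$ with $\nu_j\to\nu\in\mathcal F$. The numbers $\eps_j=e_{\nu_j}(0,1)$ are positive and tend to $0$. After rotating and passing to a subsequence, we may assume that $\eps_j$ is attained by the plane $\{x''=b_j\}$, where $x=(x',x'')\in\R^d\times\R^{n-d}$, and that $K_j\to K$. Then $\nu$ is a multiple of $\HD^d|_{\R^d}$.

Put $u_j(x)=(x''-b_j)/\eps_j$. This is an affine map, so $\cE_j(u_j,\phi)=0$ for all test functions, and $\|u_j\|_R\le R^{3/2}$ for $R\ge1$. By Lemma \ref{l:cacc}, $I_R(u_j)$ is bounded for each $R$. Along a subsequence $u_j\nu_j\to u\nu$ with $u\in L^2_{loc}(\nu)$. By Lemmas \ref{l:limit} and \ref{l:liouville}, $u$ is an affine function of $x'$. Since $\|u\|_1\le1$, its coefficients are bounded by a structural constant.

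Let $w_j(x)=u_j(x)-u(x')$. Then $w_j\nu_j\to0$ weakly, $I_R(w_j)$ is bounded for each $R$, and $\|w_j\|_R\le CR^{3/2}$ for $R\ge1$. We claim that $\|w_j\|_2\to0$. For $0<s<1$ and $x\in\spt\nu_j$, let
\[
w_j^s(x)=\frac{\int\chi((x-z)/s)w_j(z)\,d\nu_j(z)}{\int\chi((x-z)/s)\,d\nu_j(z)}.
\]
The denominator is at least $cs^d$, so Jensen's inequality gives $\|w_j-w_j^s\|_2^2\le CsI_4(w_j)$. For fixed $s$ the numerators are equicontinuous and tend to $0$ pointwise, hence uniformly on $B_2$. Letting $j\to\infty$ and then $s\to0$ proves the claim.

Let $P_j=\{x''=b_j+\eps_ju(x')\}$. Then $\dist(x,P_j)\le\eps_j|w_j(x)|$. Since $B(y_j,R)\subset B_{R+1}$,
\[
\frac{e_{\nu_j}(y_j,\rho;P_j)}{\eps_j}\le\sup_{R\ge\rho}\frac{\rho^{1/2}}{R^{3/2}}\Big(\frac{R+1}R\Big)^{d/2}\|w_j\|_{R+1}.
\]
The supremum over $\rho\le R\le1$ tends to $0$ by the claim. The supremum over $R\ge1$ is at most $C\rho^{1/2}$, with $C$ structural. Choosing $\rho$ with $C\rho^{1/2}<1/3$ gives a contradiction.
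\end{proof}

We fix these $\rho$ and $\eta$. At scales where the lemma does not apply we will use a crude bound. Comparing $B(y,R)$ with $B(x,R+r)$, we find a structural $C_2\ge1$ such that
\begin{equation}\label{e:crude}
e(y,\rho r)\le C_2\,e(x,r)\qquad\text{for }x,y\in E,\ |y-x|\le r.
\end{equation}

\begin{cor}\label{c:decay}
For every $\eps>0$ there is $\delta>0$ such that if $(x,r)$ is $\delta$-balanced and $\gamma(x,r)\le\eta$, then
\[
e(y,\rho r)\le\tfrac13e(x,r)+\eps\qquad\text{for }y\in E,\ |y-x|\le r.
\]
\end{cor}

\begin{proof}
Otherwise a limit of rescaled counterexamples would contradict Lemma \ref{l:decay}, by Corollary \ref{c:limit} and the continuity of $e$ and $\gamma$.
\end{proof}

\section{Balance implies rectifiability}\label{s:rect}

\subsection{Flatness persists on a big set}
Let $\pi$ be the orthogonal projection onto $\R^d$. A $d$-plane is \emph{$M$-horizontal} if $|w|\le M|\pi w|$ for all vectors $w$ parallel to it. We first observe that finitely many averages of the projected measure suffice to control $\gamma$.

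\begin{lemma}\label{l:tests}
For each $M\ge1$ there are an integer $m\ge1$ and functions $\psi_1,\dots,\psi_m\in C_c^\infty(\R^d)$ of integral zero with the following property. Let $\mu\in\cA$ and $\tau\le1/m$, and let $(0,1)$ be $\tau$-flat with an $M$-horizontal plane. If for some $v\in\R^d$ with $|v|\le1/m$ we have
\[
\Big|\int_{B_{1/\tau}}\psi_l(\pi y-v)\,d\mu(y)\Big|\le\frac1m,\qquad l=1,\dots,m,
\]
then $\gamma(0,1)\le\eta$.
\end{lemma}

\begin{proof}
Let $(\psi_l)_{l\ge1}$ list the first partial derivatives of a countable family which is dense in $C^1_c(\R^d)$. A Radon measure which annihilates all of them is a multiple of Lebesgue measure. Suppose that the statement fails for every $m$, with measures $\mu_m$ and parameters $\tau_m$. A subsequence converges to a measure $\nu$ carried by an $M$-horizontal plane. For fixed $l$, the integrands vanish on $\spt\mu_m\cap B_{1/\tau_m}$ outside a fixed ball, so $\int\psi_l\circ\pi\,d\nu=0$. Hence $\nu\in\mathcal F$, a contradiction.
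\end{proof}

The next proposition is the heart of the proof. It starts from a very flat ball and finds a definite amount of mass along which flatness lasts forever, or at least until balance is lost.

\begin{prop}\label{p:persist}
There is a structural $c_0>0$ such that for every $\tau>0$ there are $\eps_0,\delta>0$ with the following property. Suppose that $(x_0,r_0)$ is $\delta$-balanced and $e(x_0,r_0)\le\eps_0$. Then there is a family of pairs $(z,t)$, with $z\in E$ and $0\le t<r_0$, such that:
\begin{enumerate}[(i)]
\item the union $Z$ of the sets $E\cap\overline B(z,t)$ lies in $B(x_0,10r_0)$ and has outer $\mu$-measure at least $c_0r_0^d$;
\item for each pair $(z,t)$ and each $s>0$ with $t\le s\le r_0$, there is a $\tau$-flat pair $(x,r)$ with $\rho r\le s\le r$ and $|x-z|\le2r$;
\item if $t>0$, then $(z,t)$ is not $\delta$-balanced;
\item the points $z$ with $t=0$ lie in a Lipschitz image of $\R^d$.
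\end{enumerate}
\end{prop}

\begin{proof}
Normalize $(x_0,r_0)=(0,1)$ and put $r_j=\rho^j$. We will choose $\eps_0$ and $\delta$ so that $(0,1)$ is $\tau$-flat, and we rotate so that its plane is $\R^d$. Let $\sigma=\pi_\#(\mu|_{B_{10}})$, a measure on $\R^d$ of mass at most $10^dC_0$.

\smallskip
\noindent{\bf Step 1: the constants and the good set.} By the Hardy--Littlewood maximal theorem there is a structural $M_0\ge1$ such that
\begin{equation}\label{e:max}
\sigma(B(v,s))\le M_0s^d\quad\text{for all }s>0
\end{equation}
holds for all $v$ outside a set of measure $\frac14|B_{1/2}\cap\R^d|$. Put $M=4^{d+2}C_0M_0$. Take $m$ and $\psi_1,\dots,\psi_m$ from Lemma \ref{l:tests}, and $A\ge1$ with $\spt\psi_l\subset B_A$. Call an index $j\ge0$ \emph{defective for $v$} if
\[
\Big|r_j^{-d}\int\psi_l\Big(\frac{w-v}{r_j}\Big)d\sigma(w)\Big|>\frac1m\qquad\text{for some }l\le m.
\]
The $\ell^2$ norm in $j$ of the left side is a Littlewood--Paley square function of $\sigma$, because $\psi_l$ is smooth with integral zero. It is of weak type $(1,1)$ by vector-valued Calder\'on--Zygmund theory \cite[Chapter II, \S5]{St}, and the estimate passes to finite measures by mollification. So there is a structural $N$ such that the points with more than $N$ defective indices also form a set of measure at most $\frac14|B_{1/2}\cap\R^d|$. Let $G$ be the set of $v\in B_{1/2}\cap\R^d$ which satisfy \eqref{e:max} and have at most $N$ defective indices. Then $|G|\ge c$.

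Decreasing $\tau$ only strengthens the proposition, so we assume that
\[
\tau\le\frac{\rho}{10mM(A+4)}.
\]
Let $\eps_1$ be given by Lemma \ref{l:flat}(b) for this $\tau$. Let $j_0\ge1$ be the least integer with $M(A+3)r_{j_0}\le1$, and put $\eps_0=\eps_1/(2C_2^{N+j_0})$. Finally, let $\delta\le\eps_1$ be given by Corollary \ref{c:decay} with $\eps=\eps_0$.

\smallskip
\noindent{\bf Step 2: following the set above a point of $G$.} Fix $v\in G$. We construct points $x_j\in E$, starting with $x_0=0$ and continuing as long as $(x_j,r_j)$ is $\delta$-balanced. We claim that if $(x_i,r_i)$ is $\delta$-balanced for all $i\le j$, then:
\begin{enumerate}[(1)]
\item $e(x_j,r_j)\le\eps_1$, so that $(x_j,r_j)$ is $\tau$-flat with some plane $P_j\ni x_j$;
\item $P_j$ is $M$-horizontal;
\item every $y\in E\cap B_{10}$ with $|\pi y-v|\le Ar_j$ lies in $B(x_j,r_j/\tau)$;
\item there is $x_{j+1}\in E$ with $|x_{j+1}-x_j|\le r_j$ and $|\pi x_{j+1}-v|\le\tau r_j$.
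\end{enumerate}
For $j=0$, with $P_0=\R^d$, the first three statements are clear. For (4), take $x_1\in E$ within $\tau$ of $v$.

Now let $j\ge1$ and assume the claim for smaller indices. For $i\le j$ we have $|x_i|\le2$ and $|\pi x_i-v|\le r_i$. For $i<j$, (1) and (2) show that
\begin{equation}\label{e:cyl}
y\in E\cap B(x_i,r_i/\tau),\ \ |\pi y-v|\le Ar_i\quad\Longrightarrow\quad|y-x_i|\le M(A+3)r_i.
\end{equation}

\emph{Proof of (3).} By (3) and \eqref{e:cyl} for the index $j-1$, such a point $y$ satisfies $|y-x_j|\le M(A+4)r_{j-1}<r_j/\tau$.

\emph{Proof of (1).} Let $j_0\le i<j$. By \eqref{e:cyl} and (3), the sets $E\cap B(x_i,r_i/\tau)$ and $E\cap B_{10}$ have the same intersection with the cylinder $\{|\pi y-v|\le Ar_i\}$. Suppose that $i$ is not defective. Then Lemma \ref{l:tests} applies to $\mu_{x_i,r_i}$ and the point $(v-\pi x_i)/r_i$, whose norm is at most $\tau/\rho\le1/m$. So $\gamma(x_i,r_i)\le\eta$, and Corollary \ref{c:decay} gives
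\[
e(x_{i+1},r_{i+1})\le\tfrac13e(x_i,r_i)+\eps_0.
\]
The quantity $\max(e(x_i,r_i),2\eps_0)$ therefore does not increase at such an index. There are at most $N+j_0$ other indices, and at each of them it is multiplied by at most $C_2$, by \eqref{e:crude}. Hence $e(x_j,r_j)\le2C_2^{N+j_0}\eps_0=\eps_1$.

\emph{Proof of (2).} Suppose that some unit vector $w$ parallel to $P_j$ has $|\pi w|<1/M$. Put $s=r_j/M$, and note that $\tau r_{j-1}\le s$. For each integer $0\le q\le M/4$, flatness gives $y_q\in E$ within $s$ of $x_j+4qsw$. The balls $B(y_q,s)$ are disjoint, lie in $B_{10}$, and project into $B(v,4s)$. Thus
\[
\sigma(B(v,4s))\ge\frac{M}{4C_0}s^d=4M_0(4s)^d,
\]
contrary to \eqref{e:max}.

\emph{Proof of (4).} The point $p\in P_j$ with $\pi p=v$ satisfies $|p-x_j|\le M\tau r_{j-1}\le r_j/2$. Take $x_{j+1}\in E$ within $\tau r_j$ of $p$. This completes the induction.

\smallskip
\noindent{\bf Step 3: conclusion.} If there is a first index $j\ge1$ for which $(x_j,r_j)$ is not $\delta$-balanced, put $(z(v),t(v))=(x_j,r_j)$. Otherwise put $z(v)=\lim x_j$ and $t(v)=0$. We take the family of these pairs for $v\in G$. In both cases $|\pi z(v)-v|\le t(v)$, and $|z(v)-x_i|\le2r_i$ for each point $x_i$ constructed. So (ii) follows from (1), (iii) holds by definition, and $Z\subset B_{10}$.

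Let $G_0=\{v\in G:t(v)=0\}$. As $G_0\subset\pi(Z)$ and $\mu\ge c\HD^d|_E$, the outer measure of $Z$ is at least $c$ times that of $G_0$. The rest of $G$ is covered by the discs $\overline B(v,2t(v))$. The $5r$ covering lemma gives a disjoint subfamily for which $\sum t(v)^d$ is at least $c$ times the outer measure of $G\setminus G_0$. The corresponding balls $\overline B(z(v),t(v))$ project into these discs, so they are disjoint, and each has mass at least $ct(v)^d$. Since $|G|\ge c$, this proves (i).

Finally let $v,v'\in G_0$ be distinct, and let $j$ be the largest index with $|v-v'|\le Ar_j$. Apply (3), in the construction for $v$, to the point $y=z(v')$. We get $|z(v)-z(v')|\le(2+1/\tau)r_j\le C(\tau)|v-v'|$. So $z$ is Lipschitz on $G_0$, and it extends to $\R^d$. This proves (iv).
\end{proof}

\subsection{Uniform rectifiability}\label{ss:UR}
We prove here the ``only if'' part of Theorem \ref{t:local}(a). We use the bilateral weak geometric lemma of David and Semmes \cite[Theorem I.2.4]{DS2}, which implies the following: \emph{if for every $\tau_0>0$ the cubes which are not $\tau_0$-flat form a Carleson family, then $\mu$ is uniformly rectifiable.}

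Fix $\tau_0$. By Remark \ref{r:near} we can choose $\tau$ so that, when $(x,r)$ is $\tau$-flat, every pair $(y,s)$ with $y\in E$, $|y-x|\le(C_1+3)r$ and $\rho r\le s\le r$ is $\tau_0$-flat. Take $\eps_0$ and $\delta$ from Proposition \ref{p:persist}. Let $c_2\le1/2$ be the constant $c$ of Lemma \ref{l:flat}(a) for $\eps=\eps_0$. Choose $\delta_0$ small enough for that lemma, and so that
\begin{equation}\label{e:d0}
\begin{gathered}
\text{if $(x,r)$ is $\delta_0$-balanced, then $(y,s)$ is $\delta$-balanced}\\
\text{for $y\in E$, $|y-x|\le(C_1+1)r$ and $c_2r\le s\le r$.}
\end{gathered}
\end{equation}
For the rest of this proof, \emph{balanced} means $\delta_0$-balanced and \emph{flat} means $\tau_0$-flat. Put $J=\lceil\log_2(1/c_2)\rceil+1$.

For a cube $R$, let $\mathrm{Next}(R)$ consist of the maximal cubes $S$, among the proper descendants of $R$, such that either $S$ is unbalanced or more than $J$ of the cubes $Q$ with $S\subset Q\subset R$ are non-flat. We claim that for some $c_3>0$,
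\begin{equation}\label{e:gain}
\sum_{\substack{S\in\mathrm{Next}(R)\\ S\text{ balanced}}}\mu(S)\le(1-c_3)\mu(R)\qquad\text{whenever $R$ is balanced.}
\end{equation}

Lemma \ref{l:flat}(a) gives $(x_0,r_0)$ with $r_0\ge c_2\ell(R)$, $E\cap B(x_0,10r_0)\subset R$ and $e(x_0,r_0)\le\eps_0$. This pair is $\delta$-balanced by \eqref{e:d0}. Proposition \ref{p:persist} then provides a set $Z\subset R$ of outer measure at least $c_3\mu(R)$. Let $x\in E\cap\overline B(z,t)$ be a point of $Z$, and consider the cubes $Q\subset R$ which contain $x$.

At most $J$ of them have $\ell(Q)>r_0$. Those with $t\le\ell(Q)\le r_0$ are flat, by (ii) and the choice of $\tau$. If $t>0$, the one with $t\le\ell(Q)<2t$ is a proper descendant of $R$, and it is unbalanced by (iii) and \eqref{e:d0}. So the chain of cubes containing $x$ cannot collect more than $J$ non-flat cubes before it meets an unbalanced one. Hence $x$ lies in no balanced member of $\mathrm{Next}(R)$, and \eqref{e:gain} follows.

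Fix a cube $R_0$. Let $\mathcal T_p$ be the family obtained from $R_0$ by at most $p$ applications of $\mathrm{Next}$, and let $\Sigma_p=\sum_{R\in\mathcal T_p}\mu(R)<\infty$. By hypothesis, the measures of the unbalanced cubes in $R_0$ add up to at most $C_3\mu(R_0)$. A member of $\mathcal T_p$ other than $R_0$ is unbalanced, or belongs to $\mathrm{Next}(R)$ for an unbalanced $R$, or is counted in \eqref{e:gain} for some $R\in\mathcal T_p$. Therefore
\[
\Sigma_p\le(1+2C_3)\mu(R_0)+(1-c_3)\Sigma_p,
\]
and $\Sigma_p\le c_3^{-1}(1+2C_3)\mu(R_0)$ for all $p$.

Each cube $Q\subset R_0$ lies in a smallest member $R$ of $\bigcup_p\mathcal T_p$. The non-flat cubes associated in this way to a given $R$ cover each point at most $J$ times. So the measures of the non-flat cubes in $R_0$ add up to at most $Jc_3^{-1}(1+2C_3)\mu(R_0)$, as required. \qed

\subsection{Rectifiability}
We now prove Theorem \ref{t:local}(b). Keep the constants above, with any fixed $\tau_0$. If $\mu$ is not rectifiable, there is a compact set of positive measure which meets every Lipschitz image of $\R^d$ in a null set. By the hypothesis, it has a compact subset $F$ of positive measure such that $(x,r)$ is $\delta_0$-balanced for all $x\in F$ and all $r\le r_*$, for some $r_*>0$. (Use the hypothesis with a smaller parameter, take a closure, and apply Remark \ref{r:near}.)

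Let $x\in F$ be a density point and let $r\le r_*$. As before, Lemma \ref{l:flat}(a) and Proposition \ref{p:persist} give a set $Z\subset B(x,r)$ of outer measure at least $c_0(c_2r)^d$. The balls $\overline B(z,t)$ with $t>0$ miss $F$, by (iii) and \eqref{e:d0}. The remaining points of $Z$ meet $F$ in a null set, by (iv). Thus $\mu(B(x,r)\setminus F)\ge c_0(c_2r)^d$ for all small $r$, a contradiction. \qed

\appendix

\section{Proofs of Theorems \ref{t:main} and \ref{t:max}}\label{app}

In this appendix $d$ is again any number in $(0,n)$. The direct implications rest on a known theorem, due to David for smooth kernels \cite{Da} and to Tolsa in the following form \cite{T2}: \emph{if $\mu$ is uniformly rectifiable, then every odd $C^2$ kernel whose derivatives of order $m\le2$ are $O(|z|^{-d-m})$ defines a bounded operator on $L^2(\mu)$.}

\subsection{Proof of Theorem \ref{t:main}}

\begin{lemma}\label{l:carleson}
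If $K\in\cK$ and $T_K$ is bounded on $L^2(\mu)$, then for each $\delta>0$ the cubes which are not $\delta$-balanced form a Carleson family.
\end{lemma}

\begin{proof}
Constants here may depend on $\delta$ and on the norm of $T_K$. Fix a cube $R$. For each unbalanced $Q\subset R$, choose a test function $\phi_Q$ supported in $B(x_Q,\ell(Q)/\delta)$, with $\Lip\phi_Q\le1/\ell(Q)$ and $|\cE(\id,\phi_Q)|>\delta\ell(Q)^d$.

If $\ell(Q')\le\ell(Q)$, then $|\int\phi_Q\phi_{Q'}\,d\mu|\le C\ell(Q')^{d+1}/\ell(Q)$, since $\phi_{Q'}$ has mean zero. The integral vanishes unless the supports meet. Schur's test with weights $\ell(Q)^{d/2}$ shows that the Gram matrix of the functions $\ell(Q)^{-d/2}\phi_Q$ is bounded on $\ell^2$. Hence
\[
\sum_Q\ell(Q)^{-d}\Big|\int f\phi_Q\,d\mu\Big|^2\le C\|f\|_{L^2(\mu)}^2.
\]

Let $U=B(x_R,(C_1+2/\delta)\ell(R))$, and let $f$ be a weak limit point in $L^2(\mu)$ of $T_{K,\eps}1_U$ as $\eps\to0$. Then $\|f\|_{L^2(\mu)}^2\le C\ell(R)^d$, and by antisymmetry $\int f\phi_Q\,d\mu=\cE^U(\id,\phi_Q)$. Using \eqref{e:tail2},
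\[
\delta^2\sum_Q\ell(Q)^d\le C\|f\|_{L^2(\mu)}^2+C\sum_{Q\subset R}\ell(Q)^d\Big(\frac{\ell(Q)}{\ell(R)}\Big)^2\le C\mu(R).\qedhere
\]
\end{proof}

Let $K$ be distance-standard with $T_K$ bounded. Componentwise, the adjoint of $T_{K,\eps}$ is $-T_{\check K,\eps}$, where $\check K(z)=K(-z)$. So the operator with kernel $K+\check K$ is bounded, and this kernel belongs to $\cK$ for a suitable $\Lambda$. Lemma \ref{l:carleson}, \eqref{e:nonint} and Section \ref{ss:UR} show that $d$ is an integer and $\mu$ is uniformly rectifiable. For even $K$ the converse is the theorem quoted above. This proves Theorem \ref{t:main}. The same theorem and Lemma \ref{l:carleson}, with $K\equiv1$, give the ``if'' part of Theorem \ref{t:local}(a). \qed

\begin{proof}[Proof of Corollary \ref{c:var}]
Define $\cE_a$ as in Section \ref{ss:pairing}, with $a(x,y)$ in place of $K(x-y)$. The proofs of \eqref{e:tail2} and Lemma \ref{l:carleson} use only the symmetry of $a$ and the bounds on $a$ and $\nabla_xa$. So for all $Q$ outside a Carleson family, $|\cE_a(\id,\phi)|\le\frac\delta2\ell(Q)^d$ for all $\phi$ as in Definition \ref{d:bal}.

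Suppose also that $a$ is within $\eps$ of $K$ near $Q$, as in the hypothesis. Split $\cE_a-\cE$ into the pairs with $|x-y|<\eps\ell(Q)$, the other pairs in $B(x_Q,\ell(Q)/\eps)$, and the tail. This gives
\[
|\cE_a(\id,\phi)-\cE(\id,\phi)|\le C(\delta)\,\eps\log(1/\eps)\,\ell(Q)^d
\]
for small $\eps$. Thus $Q$ is $\delta$-balanced once $\eps$ is small enough, and Theorem \ref{t:local}(a) applies.
\end{proof}

\subsection{Proof of Theorem \ref{t:max}}
If $\mu$ is rectifiable, it is carried by countably many Lipschitz graphs $\Gamma$ and is absolutely continuous with respect to $\HD^d$. On each graph $T_K$ is bounded on $L^2(\HD^d|_\Gamma)$. By Calder\'on--Zygmund theory, its maximal truncation maps finite measures into $L^{1,\infty}(\HD^d|_\Gamma)$ \cite[Chapter 2]{T3}. So $T_K^{\max}<\infty$ almost everywhere.

Conversely, suppose that $T_K^{\max}<\infty$ almost everywhere, and fix an open ball $U$. Up to a null set, $E\cap U$ is a countable union of compact sets $F$ on each of which $\sup_\eps|T_{K,\eps}1_U|$ is bounded. Fix one of them, put $h=\frac12\dist(\cdot,F)$, and let
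\[
f_\eps(x)=\int_{\{y\in U:\ |x-y|>\max(\eps,h(x),h(y))\}}k(x-y)(x-y)\,d\mu(y).
\]
With $t=\max(\eps,h(x))$, the condition on $|x-y|$ holds when $|x-y|>2t$ and fails when $|x-y|\le t$. If $x'\in F$ is a closest point to $x$, the usual kernel estimates therefore give $|f_\eps(x)-T_{K,t}1_U(x')|\le C$. So the $f_\eps$ are uniformly bounded. Let $f$ be a weak-$*$ limit point in $L^\infty(\mu|_U)$ as $\eps\to0$.

Let $x$ be a density point of $F$ and a Lebesgue point of $f$. Fix $\delta$, and let $\phi$ be as in Definition \ref{d:bal}, with $r$ small. By antisymmetry, $\cE^U(\id,\phi)-\int f\phi\,d\mu$ is the contribution to $\cE^U$ of the pairs with $|y-z|\le\max(h(y),h(z))$. These pairs satisfy $|y-z|\le2\min(h(y),h(z))$. Hence the difference is at most
\[
\frac Cr\int_{B(x,r/\delta)}h\,d\mu\le\frac C\delta\,\mu(B(x,r/\delta)\setminus F)=o(r^d).
\]
Also $\int f\phi\,d\mu=\int(f-f(x))\phi\,d\mu=o(r^d)$, and $\cE(\id,\phi)-\cE^U(\id,\phi)=O(r^{d+1})$ by \eqref{e:tail2}. These estimates are uniform in $\phi$. So $(x,r)$ is $\delta$-balanced for all small $r$, and Theorem \ref{t:local}(b) completes the proof. \qed

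\begin{rmk}\label{r:pos}
Let $E$ be the set of sums $\sum_{j\le m}a_j10^j$ with $m\in\Z$ and $a_j\in\{0,1\}$, placed on a line in $\R^n$. It is Ahlfors regular of dimension $\log2/\log10$, and all its non-zero distances lie in the intervals $10^j[8/9,10/9]$. Let $K\ge0$ be smooth, radial and not identically zero, with $K(10z)=K(z)$, and let it vanish at these radii. Then $T_K=0$ on $E$. So some lower bound on $K$ is needed in Theorems \ref{t:main} and \ref{t:max}.
\end{rmk}

\end{document}
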